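\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\dlow}{\underline d_s}
\newcommand{\dup}{\overline d_s}

\title[Spectral dimension and rough isometries]
{Rough-isometry invariance of the spectral dimension\\ of unimodular random graphs}
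\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the almost-sure spectral dimension of a bounded-degree unimodular random graph is preserved by equivariant rough isometries. Every value below~$4$ is preserved, and so is the value~$4$ of the lower spectral dimension. No finite value above~$4$ is. More precisely, a rough isometry can reduce a lower spectral dimension $d>4$ to a value arbitrarily close to $5-4/d$, but no further. The positive results rest on an almost-sure comparison principle for the sums $\sum_{k\le n}k\,\sP^{2k}(o,o)$, which needs only a first moment of the conductances. As a by-product, an invariantly non-amenable unimodular graph of finite mean degree has lower spectral dimension at least~$5$, and this value is attained.
\end{abstract}

\maketitle

\section{Introduction and Results}
\noindent
The decay exponent of the return probability, known as the spectral dimension, is among the most studied characteristics of infinite random graphs. To define it, let a \emph{network} $G=(V,c)$ be a countable set~$V$ with a symmetric function $c\colon V\times V\to[0,\infty)$ such that $\{y\colon c(x,y)>0\}$ is finite and non-empty for each~$x$. We call $G$ a \emph{graph} when $c$ is integer valued, in which case $c$ counts edges. The random walk on $G$ has transition probabilities
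\begin{equation}
\sP(x,y):=\frac{c(x,y)}{\pi(x)},\qquad\text{where}\quad \pi(x):=\sum_y c(x,y).
\end{equation}
For $G$ infinite and connected, the lower and upper spectral dimensions are
\begin{equation}
\dlow(G):=\liminf_{n\to\infty}\frac{-2\log \sP^{2n}(x,x)}{\log n},\qquad
\dup(G):=\limsup_{n\to\infty}\frac{-2\log \sP^{2n}(x,x)}{\log n},
\end{equation}
and $d_s(G)$ denotes their common value when they agree. Since $\sP^{2n}(x,x)$ is non-increasing in~$n$, a change of $x$ alters it by at most a bounded factor.

We are concerned with random rooted networks $(G,o)$ that are \emph{unimodular} (Aldous and Lyons~\cite{AL}). This means that the Mass-Transport Principle
\begin{equation}
\label{E:MTP}
\E\sum_{x\in V}\Phi(G,o,x)=\E\sum_{x\in V}\Phi(G,x,o)
\end{equation}
holds for all measurable $\Phi\ge0$ that are invariant under isomorphisms. The class contains Cayley graphs, their percolation clusters, stationary conductances on~$\Z^d$ and local limits of finite graphs.

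It is natural to ask whether $d_s$ depends only on the large-scale geometry of~$G$. In physics this idea goes under the name of geometrical universality (Burioni and Cassi~\cite{BC}; see also Hattori, Hattori and Watanabe~\cite{HHW}). For Cayley graphs, invariance of the return probability under rough isometries is a theorem of Pittet and Saloff-Coste~\cite{PSC}. Beyond the transitive case, three kinds of statements are available. Polynomial bounds on $\sup_x\sP^{2n}(x,x)$ are equivalent to Sobolev or Nash inequalities and so are stable (Varopoulos~\cite{V}, Carlen, Kusuoka and Stroock~\cite{CKS}). The \emph{averaged} return probability in continuous time is monotone in the jump rates (Fontes and Mathieu~\cite{FM}, Aldous and Lyons~\cite{AL}, Lyons~\cite{L}). Finally, the diagonal of the resolvent obeys a variational principle, which makes any value $d_s<2$ stable on all graphs of bounded degree.

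These results leave the question open for the \emph{almost-sure} exponent of a transient graph. The supremum and the average may both be dominated by rare regions, and the diagonal of the resolvent stays bounded. A similar gap appears in the general theory of Lee~\cite{Lee1,Lee2}, which bounds $d_s$ from above by geometric exponents but, in the transient regime, bounds it from below only by~$2$.

That rare regions can affect even the almost-sure decay is known from bounded i.i.d.\ conductances on~$\Z^d$. Berger, Biskup, Hoffman and Kozma~\cite{BBHK} proved that there
\begin{equation}
\label{E:BBHK}
\sP^{2n}(0,0)=\begin{cases}O(n^{-d/2}),&d<4,\\ O(n^{-2}\log n),\quad&d=4,\\ O(n^{-2}),&d>4,\end{cases}
\end{equation}
and that no faster rate is valid for all conductance laws when $d>4$. The same is true for $d=4$ by Biskup and Boukhadra~\cite{BB}. These examples rely on arbitrarily small conductances, and so they do not decide the question for rough isometries.

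To state our results we need a way to compare two unimodular networks. Write
\[
\EE(f):=\frac12\sum_{x,y}c(x,y)\bigl[f(x)-f(y)\bigr]^2
\]
and let $\|\cdot\|_p$ be the norm of $\ell^p(\pi)$. Objects attached to a second network $G'$ carry a prime.

\begin{definition}
A map $\varphi\colon V'\to V$ with finite fibers is \emph{$K$-regular} if
\begin{equation}
\label{E:regular}
\EE'(f\circ\varphi)\le K\EE(f)\quad\text{and}\quad
\|f\circ\varphi\|_{\ell^2(\pi')}^2\le K\|f\|_{\ell^2(\pi)}^2
\end{equation}
for all finitely supported $f\colon V\to\R$. For random networks we write $G'\preceq G$ if $G$ is infinite and connected, $\E\pi(o)<\infty$, and there is a $K$-regular map $\varphi$, with $K$ non-random, such that \eqref{E:MTP} remains valid when $\Phi$ may also depend on $G'$ and~$\varphi$. Here $G'$ need not be connected.
\end{definition}

For instance, $G'$ may be obtained from $G$ by decreasing conductances or by an invariant percolation. We call two infinite connected unimodular graphs of bounded degree \emph{equivariantly roughly isometric} if there is a unimodular marked graph on $V\sqcup V'$ which records both graphs and a rough isometry in each direction, with non-random constants. The two laws are recovered by conditioning the root to lie in~$V$ or in~$V'$. A rough isometry of bounded-degree graphs has bounded fibers and sends neighbors to vertices at bounded distance, so it is regular. Hence $G'\preceq G$ and $G\preceq G'$ in this situation. Our main result is:

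\begin{theorem}
\label{T:main}
Let $G$ and $G'$ be equivariantly roughly isometric unimodular random graphs of bounded degree and set $d:=\dlow(G')\in[0,\infty]$. The following holds almost surely:
\begin{enumerate}
\item If $d\le4$, then $\dlow(G)=d$. If $d<4$ and $d_s(G')$ exists, then $d_s(G)$ exists as well.
\item If $d>4$, then $\dlow(G)\ge5-4/d$.
\end{enumerate}
\end{theorem}

Neither the threshold nor the bound above it can be improved:

\begin{theorem}
\label{T:sharp}
Let $d\in(4,\infty)$ and $\epsilon>0$. Each of the following occurs almost surely for some pair of equivariantly roughly isometric unimodular random graphs of bounded degree:
\begin{enumerate}
\item $d_s(G')$ exists and equals $d$, while $\dup(G)\le5-\frac2{d-2}+\epsilon$.
\item $\dlow(G')=d$, while $\dlow(G)\le5-\frac4d+\epsilon$.
\end{enumerate}
In both cases $G$ and $G'$ differ only in the multiplicities of their edges.
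\end{theorem}

Note that $5-\frac2{d-2}<d$ for all $d>4$. Thus the spectral dimension is a large-scale invariant up to dimension four and depends on local details beyond it.

We derive Theorem~\ref{T:main} from a one-sided comparison, which may be viewed as an almost-sure version of Rayleigh monotonicity for the sums
\begin{equation}
B_n(x):=\sum_{k=0}^n(k+1)\,\sP^{2k}(x,x).
\end{equation}

\begin{theorem}
\label{T:compare}
Suppose $G'\preceq G$ and let $\psi\colon\{0,1,\dots\}\to(0,\infty)$ be non-random and non-increasing. Almost surely, the following holds for all $x\in V'$ and $y\in V$, with random implicit constants:
\begin{enumerate}
\item $B_n(y)=O\bigl((\log n)^4B'_n(x)\bigr)$.
\item If $\sP'^{\,2n}(x,x)=O(\psi(n))$, then $B_n(y)=O\bigl(\sum_{k=0}^n(k+1)\psi(k)\bigr)$.
\item If $G$ is a graph and $\sP'^{\,2n}(x,x)=O(n^{-d/2})$ for some $d>4$, then $\dlow(G)\ge5-4/d$.
\end{enumerate}
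\end{theorem}

Unlike a non-amenable Cayley graph, a unimodular graph that is invariantly non-amenable (in the sense of \cite[Section~8]{AL}) can have finite spectral dimension; see the example from~\cite{AHNR} discussed in~\cite{Lee1}. Our results identify the smallest possible value:

\begin{corollary}
\label{C:five}
An ergodic, invariantly non-amenable unimodular random graph of finite mean degree has $\dlow\ge5$ almost surely. There is such a graph with bounded degrees and $d_s=5$.
\end{corollary}

The number four enters because $B_n$ is essentially the squared $\ell^2$-norm of the Green function at time scale~$n$, and this diverges polynomially exactly when $d_s<4$. An almost-sure bound holds uniformly on some invariant set~$A$ of positive density. There it yields a Faber-Krahn inequality, which passes from $G'$ to~$G$. The complement of $A$ may contain arbitrarily deep traps but, by stationarity, they change the bound on $B_n$ only by a finite factor. Above dimension four, the return probability can instead be dominated by paths that spend most of their time in one trap. The weight of such paths is a product over order-$\log n$ scales, and a bounded change on each scale then shifts the exponent.

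\begin{remarks}
(1) Since $n^2\sP^{2n}(y,y)\le2B_n(y)$, Theorem~\ref{T:compare}(2) gives the three bounds in \eqref{E:BBHK} whenever $G'\preceq G$ and $G'$ has return probability $O(n^{-d/2})$, for any real $d>0$. The case of~\cite{BBHK} is recovered by taking for $G'$ a supercritical cluster of strong edges and using the bound of Barlow~\cite{Barlow}. By the examples of~\cite{BBHK,BB}, the rates for $d\ge4$ are optimal in this generality.

(2) Several of our tools come from earlier work. Observing the walk on a good set and controlling its excursions by an ergodic theorem is the method of~\cite{BBHK}, where the good set is a percolation cluster with known isoperimetry. Here it is defined by the return probabilities themselves. Green functions are compared as quadratic forms in \cite[Lemma~6.3]{BB}, and our lower bounds combine trapping with Cauchy-Schwarz as in \cite{BBHK} and \cite[Section~2]{BB}. That bounded perturbations compound along long paths is the mechanism behind the instability of the Liouville property (T.~Lyons~\cite{TL}) and of mixing times (Ding and Peres~\cite{DP}, Hermon~\cite{H}).

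(3) For $d=4$ we prove invariance of the lower spectral dimension only; we do not know whether existence of the limit is preserved too. We make no claim about rough isometries that are not equivariant.
\end{remarks}

In Section~\ref{sec2} we reduce Theorems~\ref{T:main} and~\ref{T:compare} to a Key Lemma on the Green function, which is proved in Section~\ref{sec3}. Section~\ref{sec4} constructs the graphs for Theorem~\ref{T:sharp} and proves that theorem subject to two estimates on an auxiliary chain. These estimates and Corollary~\ref{C:five} are established in Section~\ref{sec5}.

\section{Main steps of the proof}
\label{sec2}
\noindent
We first check that the comparison theorem implies the main result.

\begin{proof}[Proof of Theorem~\ref{T:main} from Theorem~\ref{T:compare}]
Part (2) follows from Theorem~\ref{T:compare}(3), applied with exponents increasing to~$d$. Next, for any $\delta<\min\{d,4\}$ we have $B'_n(x)=O(n^{2-\delta/2})$. Theorem~\ref{T:compare}(1) and the bound $n^2\sP^{2n}(y,y)\le2B_n(y)$ then give $\dlow(G)\ge\delta$. Hence $\dlow(G)\ge\min\{d,4\}$.

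Suppose $d\le4$. If we had $\dlow(G)>d$, the two bounds just proved, with the roles of $G$ and $G'$ exchanged, would give $\dlow(G')>d$. So $\dlow(G)=d$.

Finally, let $d_s(G')=d<4$. Then $B'_n(x)=n^{2-d/2+o(1)}$ and, by Theorem~\ref{T:compare}(1) in both directions, also $B_n(y)=n^{2-d/2+o(1)}$. For $\epsilon>0$ and $\bar n:=\lceil n^{1+\epsilon}\rceil$, monotonicity of the return probability yields
\[
(\bar n+1)^2\,\sP^{2n}(y,y)\ge B_{\bar n}(y)-B_n(y)=\bar n^{\,2-d/2+o(1)}.
\]
Thus $\dup(G)\le(1+\epsilon)d$, and $\epsilon$ is arbitrary.
\end{proof}

The proof of Theorem~\ref{T:compare} works with the symmetric kernels
\begin{equation}
g_s(x,y):=\frac1{\pi(y)}\sum_{k\ge0}s^k\,\sP^k(x,y),\qquad 0<s<1.
\end{equation}
By reversibility, $\pi(x)\|g_s(x,\cdot)\|_2^2=\sum_k(k+1)s^k\,\sP^k(x,x)$. The Spectral Theorem shows that $\sP^{2k+1}(x,x)$ and $\sP^{2k+2}(x,x)$ are both at most $\sP^{2k}(x,x)$. Also, every non-increasing $\psi\ge0$ satisfies
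\begin{equation}
\label{E:Abel}
\sum_{k\ge0}(k+1)s^k\psi(k)\le3\sum_{k=0}^n(k+1)\psi(k)\qquad\text{for } s=1-1/n,
\end{equation}
because the terms with $k>n$ add up to at most $n^2\psi(n)$. It follows that, for an absolute constant~$C$,
\begin{equation}
\label{E:bubble}
C^{-1}B_n(x)\le\pi(x)\|g_s(x,\cdot)\|_2^2\le CB_n(x),\qquad s=1-1/n,\ n\ge2.
\end{equation}

The following notion carries the information from $G'$ to~$G$. For a finite non-empty $S\subset V$, let $\lambda_s(S)$ be the largest eigenvalue of the matrix $(g_s(x,y))_{x,y\in S}$. A bounded continuous function $h\colon(0,\infty)\to(0,\infty)$ is an \emph{$s$-profile} of a set $A\subset V$ if
\begin{equation}
\lambda_s(S)\le v\,h(v)\qquad\text{whenever $S\subset A$ and $1\le|S|\le v$}.
\end{equation}

\begin{lemma}
\label{L:transfer}
Let $\varphi\colon V'\to V$ be $K$-regular, let $A'\subset V'$ and let $h>0$ be bounded and continuous. Suppose that
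\begin{equation}
\label{E:rows}
\sum_{y\in S'}g'_s(x,y)\le v\,h(v)\qquad\text{whenever $x\in S'\subset A'$ and $|S'|\le v$}.
\end{equation}
Then $Kh$ is an $s$-profile of every subset of $\varphi(A')$.
\end{lemma}

\begin{proof}
The quadratic form of $1-s\sP$ on $\ell^2(\pi)$ is $\EE_s(f):=s\EE(f)+(1-s)\|f\|_2^2$. So, for finitely supported~$\chi$,
\begin{equation}
\label{E:var}
\sum_{x,y}\chi(x)g_s(x,y)\chi(y)=\sup_f\Bigl\{2\sum_x\chi(x)f(x)-\EE_s(f)\Bigr\},
\end{equation}
where $f$ ranges over finitely supported functions. Let $\chi$ be supported in a finite set $S\subset\varphi(A')$. Choose $S'\subset A'$ that $\varphi$ maps bijectively onto~$S$ and put $\chi':=(\chi\circ\varphi)\1_{S'}$. By \eqref{E:regular}, the expression in braces is at most
\[
2\sum_x\chi'(x)f(\varphi(x))-K^{-1}\EE'_s(f\circ\varphi).
\]
By \eqref{E:var} for $G'$, this is at most $K\sum_{x,y}\chi'(x)g'_s(x,y)\chi'(y)$. Hence $\lambda_s(S)\le K\lambda'_s(S')$. The largest eigenvalue of a non-negative matrix is at most its largest row sum, so \eqref{E:rows} finishes the proof.
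\end{proof}

A profile refers only to pairs of points in~$A$. Unimodularity is what lets us conclude something about all of~$V$. Call $A$ \emph{invariant} if $\1_A(x)$ is a measurable function of the isomorphism class of the network, with its decorations, rooted at~$x$.

\begin{lemma}[Key Lemma]
\label{L:key}
Let $(G,o)$ be a unimodular network, possibly decorated, with $\E\pi(o)<\infty$. Let $p>1$ and $L\ge1$, and let $A$ be an invariant set on which $1/L\le\pi\le L$. There is a random variable $Z$ such that, on $\{o\in A\}$,
\begin{equation}
\label{E:key}
\sum_{y\in V}g_s(o,y)^p\,\pi(y)\le Z\int_0^\infty h(v)^p\dd v
\end{equation}
for all $s\in(0,1)$ and all $s$-profiles $h$ of~$A$. Moreover,
\begin{equation}
\label{E:weak}
\PP(o\in A,\,Z>r)\le C/r,\qquad r>0,
\end{equation}
where $C$ depends only on $p$, $L$ and $\E\pi(o)$.
\end{lemma}

It will be important that $C$ does not depend on the density of~$A$. We also need the standard fact, reproved in Section~\ref{sec3}, that on every infinite connected \emph{graph}
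\begin{equation}
\label{E:oneD}
k_t(x,y):=\frac{\ee^{-t(1-\sP)}(x,y)}{\pi(y)}\le\frac4{\sqrt t},\qquad t>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:compare} from Key Lemma]
An almost-sure property of the root holds almost surely at all vertices \cite[Lemma~2.3]{AL}, and the conclusions do not depend on the choice of~$y$. So it suffices to treat $y=o$ and $x\in\varphi^{-1}(o)$. Fix an integer $L\ge1$ and, for $A'\subset V'$, write
\[
[A']:=\varphi(A')\cap\{1/L\le\pi\le L\}.
\]
Constants denoted by $C$ may depend on $K$, $L$ and $\E\pi(o)$.

\smallskip
(1) Let $n=2^k$ with $k\ge1$, let $s=1-1/n$ and, for $j\ge0$, define
\[
A'_{k,j}:=\bigl\{x\in V'\colon\pi'(x)\ge1/L,\ B'_n(x)\le2^j\bigr\}.
\]
For $x\in S'\subset A'_{k,j}$, Cauchy-Schwarz and \eqref{E:bubble} bound the sum in \eqref{E:rows} by $C(2^j|S'|)^{1/2}$. That sum is also at most $L\sum_yg'_s(x,y)\pi'(y)=Ln$. By Lemma~\ref{L:transfer}, the invariant set $[A'_{k,j}]$ has the $s$-profile
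\[
h(v):=C2^{j/2}\min\{1,\,v^{-1/2},\,n/v\},\qquad\text{with}\quad\int_0^\infty h(v)^2\dd v\le C2^jk.
\]
The Key Lemma with $p=2$ and \eqref{E:bubble} now give
\[
\PP\bigl(o\in[A'_{k,j}],\ B_n(o)>2^jk^4\bigr)\le Ck^{-3}.
\]
This is summable over $k\ge1$ and $0\le j\le2k+2$, so almost surely only finitely many of these events occur, for every~$L$.

Given $x\in\varphi^{-1}(o)$, choose $L$ with $\pi'(x)\ge1/L$ and $1/L\le\pi(o)\le L$. We have $1\le B'_n(x)\le2^{2k+2}$. Taking the least $j$ with $B'_n(x)\le2^j$, we obtain $B_n(o)\le2k^4B'_n(x)$ for all large~$k$. Since $B_{2n}\le4B_n$, the claim extends to all~$n$.

\smallskip
(2) Consider the set
\[
A':=\bigl\{x\in V'\colon\pi'(x)\ge1/L,\ \sP'^{\,2k}(x,x)\le L\psi(k)\text{ for all }k\ge0\bigr\}.
\]
For $x,y\in A'$, Cauchy-Schwarz gives $\sP'^{\,k}(x,y)/\pi'(y)\le L^2\psi(\lfloor k/2\rfloor)$. The sum of these ratios over $y\in A'$ is at most~$L$. By Lemma~\ref{L:transfer},
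\begin{equation}
\label{E:hs}
h_s(v):=2KL^2\sum_{k\ge0}s^k\min\{1/v,\,\psi(k)\}
\end{equation}
is an $s$-profile of $[A']$. For $\alpha\ge\beta>0$ we have
\[
\int_0^\infty\min\{1/v,\alpha\}\min\{1/v,\beta\}\dd v=\beta\bigl(2+\log(\alpha/\beta)\bigr),
\]
and therefore
\begin{equation}
\label{E:h2}
\int_0^\infty h_s(v)^2\dd v\le C\sum_{0\le j\le k}s^k\psi(k)\Bigl(2+\log\frac{\psi(j)}{\psi(k)}\Bigr).
\end{equation}
Put $\rho:=(k+1)/(j+1)$. The inequality $\log z\le z$, with $z=\psi(j)/(\rho^2\psi(k))$, shows that
\[
s^k\psi(k)\log\frac{\psi(j)}{\psi(k)}\le2s^k\psi(k)\log\rho+s^j\psi(j)\rho^{-2}.
\]
Now $\sum_{j\le k}\log\rho\le k+1$ for fixed $k$, and $\sum_{k\ge j}\rho^{-2}\le2(j+1)$ for fixed~$j$. So the right-hand side of \eqref{E:h2} is at most $C\sum_k(k+1)s^k\psi(k)$. By the Key Lemma, \eqref{E:Abel} and \eqref{E:bubble},
\[
B_n(o)\le CZ\sum_{k=0}^n(k+1)\psi(k),\qquad n\ge2,
\]
on the event $\{o\in[A']\}$, where $Z<\infty$ almost surely. If some $x\in\varphi^{-1}(o)$ satisfies the hypothesis of~(2), then this event occurs for $L$ large enough.

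\smallskip
(3) We may assume that $d$ is a fixed rational number. Set $a:=d/2>2$ and take $\psi(k):=(k+1)^{-a}$ in the construction above. Then \eqref{E:hs} is at most a constant times $\min\{1,v^{1/a-1}\}$, uniformly in~$s$. Fix $p$ with $a/(a-1)<p<2$. Letting $s\uparrow1$ in \eqref{E:key} shows that
\[
u:=\lim_{s\uparrow1}g_s(o,\cdot)\in\ell^p(\pi)
\]
almost surely on $\{o\in[A']\}$. As $\pi\ge1$, also $u\in\ell^2(\pi)$.

Write $\Delta:=1-\sP$, so that $\Delta u=\1_{\{o\}}/\pi(o)$. By \eqref{E:oneD}, the norm of $\ee^{-t\Delta}$ from $\ell^1(\pi)$ to $\ell^2(\pi)$ is at most $2t^{-1/4}$. By Riesz-Thorin interpolation, its norm from $\ell^p(\pi)$ to $\ell^2(\pi)$ is at most $2t^{-(2/p-1)/4}$. Since $\Delta\ee^{-t\Delta}$ has norm at most $1/t$ on $\ell^2(\pi)$,
\[
k_{4t}(o,o)=\|\ee^{-2t\Delta}\Delta u\|_2^2\le t^{-2}\|\ee^{-t\Delta}u\|_2^2\le4\,t^{-3/2-1/p}\,\|u\|_p^2.
\]
A Poisson variable with mean $n$ is even and at most $2n$ with probability tending to~$1/2$. Hence $\sP^{2n}(o,o)\le3\pi(o)k_n(o,o)$ for large~$n$, and $\dlow(G)\ge3+2/p$. Letting $p$ decrease to $a/(a-1)$ along a sequence gives $\dlow(G)\ge5-2/a=5-4/d$.
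\end{proof}

\section{Proof of Key Lemma}
\label{sec3}
\noindent
Let $X$ be the random walk on $G$, with law $P^x$ when started from~$x$. We record its visits to $A$ and kill it with probability $1-s$ at each step. Thus, with $T:=\inf\{k\ge1\colon X_k\in A\}$, let
\begin{equation}
\sQ_s(x,y):=E^x\bigl(s^T;\,T<\infty,\ X_T=y\bigr),\qquad x,y\in A,\ 0<s\le1.
\end{equation}
This kernel is substochastic and, by path reversal, reversible with respect to~$\pi$. Two things have to be controlled: the decay of its heat kernel, and the contribution of the vertices outside~$A$. For the first we use Nash's argument in the form given by Grigor'yan~\cite{G}.

\begin{lemma}
\label{L:Nash}
Let $\sQ$ be a substochastic kernel on a countable set, reversible with respect to a measure $\pi$ with $\inf\pi>0$, and let $D(f):=\langle f,(1-\sQ)f\rangle_\pi$. Let $\vartheta>0$ be continuous on $(0,\infty)$ and integrable near zero. Suppose that
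\begin{equation}
\label{E:FK}
\|f\|_2^2\le w\,\vartheta(w)\,D(f)\qquad\text{whenever }\pi(\operatorname{supp}f)\le w.
\end{equation}
Then $q_t(x,y):=\ee^{-t(1-\sQ)}(x,y)/\pi(y)$ satisfies
\begin{equation}
q_t(x,y)\le\frac4w\qquad\text{for all }t\ge\theta(w):=2\int_0^w\vartheta(r)\dd r.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and let $u_t:=q_t(x,\cdot)$, $I(t):=\|u_t\|_2^2=q_{2t}(x,x)$ and $w_t:=4/I(t)$. Since $\|u_t\|_1\le1$, the function $f:=(u_t-I(t)/4)_+$ satisfies $\pi(\operatorname{supp}f)\le w_t$ and $\|f\|_2^2\ge I(t)/2$. Truncation does not increase the Dirichlet form~$D$, so
\[
-I'(t)=2D(u_t)\ge2D(f)\ge\frac{I(t)}{w_t\,\vartheta(w_t)}.
\]
This reads $\vartheta(w_t)\frac{\mathrm d}{\mathrm dt}w_t\ge1$, whence $\theta(w_t)\ge2t$. If $2t\ge\theta(w)$, we thus have $w_t\ge w$, that is, $q_{2t}(x,x)\le4/w$. The off-diagonal bound follows by Cauchy-Schwarz.
\end{proof}

The bound \eqref{E:oneD} is a special case. Indeed, let $f$ be supported on a finite set $S$ in an infinite connected graph. Every point of $S$ is joined to the complement of $S$ by a path of at most $|S|$ edges, so $\max f^2\le|S|\EE(f)$. Hence $\|f\|_2^2\le\pi(S)^2\EE(f)$, which is \eqref{E:FK} for $\sQ=\sP$ and $\vartheta(w)=w$.

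To handle the complement of $A$, let $H:=\inf\{k\ge0\colon X_k\in A\}$ and, for $z\in A$, define
\begin{equation}
\tau(z):=\frac1{\pi(z)}\sum_{y\in V}\pi(y)P^y(H<\infty,\,X_H=z),\qquad
\tau^*(z):=\sup_{n\ge1}\frac1n\sum_{j=0}^{n-1}(\sQ_1^j\tau)(z).
\end{equation}

\begin{lemma}
\label{L:hiding}
For $o\in A$, $s\in(0,1)$ and $p>1$,
\begin{equation}
\label{E:sweep}
\sum_{y\in V}g_s(o,y)^p\pi(y)\le\sum_{z\in A}g_s(o,z)^p\,\tau(z)\pi(z).
\end{equation}
Under the assumptions of the Key Lemma, $\PP(o\in A,\,\tau^*(o)>r)\le L\,\E\pi(o)/r$ for all $r>0$.
\end{lemma}

\begin{proof}
The walk cannot visit $o$ before time $H$, so $g_s(y,o)=E^y(s^Hg_s(X_H,o);H<\infty)$. By symmetry of $g_s$ and Jensen's inequality,
\[
g_s(o,y)^p\le\sum_{z\in A}P^y(H<\infty,\,X_H=z)\,g_s(o,z)^p.
\]
Summing against $\pi(y)$ gives \eqref{E:sweep}.

Let $\mu$ be the finite measure on rooted networks with density $\pi(o)\1_A(o)$ with respect to~$\PP$. Applying \eqref{E:MTP} to the mass $\pi(y)P^y(H<\infty,X_H=z)$ sent from $y$ to $z$ shows that $\int\tau(o)\dd\mu\le\E\pi(o)$. The kernel $\sQ_1$ acts on functions of the rooted network by moving the root. For such a function $f\ge0$, \eqref{E:MTP} and reversibility give
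\[
\int\sQ_1f\dd\mu=\E\Bigl(\1_A(o)f(o)\sum_{y\in A}\pi(y)\sQ_1(y,o)\Bigr)\le\int f\dd\mu.
\]
So $\sQ_1$ is a positive contraction of both $L^1(\mu)$ and $L^\infty(\mu)$. Hopf's maximal inequality for such operators \cite[Section~1.6]{K} states that $\mu(\tau^*(o)>r)\le r^{-1}\int\tau(o)\dd\mu$. It remains to use $\pi\ge1/L$ on~$A$.
\end{proof}

\begin{proof}[Proof of Key Lemma]
Let $o\in A$, let $h$ be an $s$-profile of $A$ with $\int h^p<\infty$, and let $q_t$ and $D$ be associated with $\sQ_s$ as in Lemma~\ref{L:Nash}. Decomposing paths at their visits to~$A$ yields
\begin{equation}
\label{E:trace}
g_s(x,y)=\frac{(1-\sQ_s)^{-1}(x,y)}{\pi(y)}=\int_0^\infty q_t(x,y)\dd t,\qquad x,y\in A.
\end{equation}
If $f$ is supported in a finite set $S\subset A$, then Cauchy-Schwarz and $\pi\le L$ give
\[
\|f\|_2^4\le D(f)\,\bigl\langle f,(1-\sQ_s)^{-1}f\bigr\rangle_\pi\le D(f)\,L\,\lambda_s(S)\,\|f\|_2^2.
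\]
As $|S|\le L\pi(S)$, condition \eqref{E:FK} holds with $\vartheta(w):=L^2h(Lw)$. Since $vh(v)\ge g_s(o,o)>0$ for $v\ge1$, the function $\theta$ is a bijection of $(0,\infty)$. Lemma~\ref{L:Nash} now shows that, for all $z\in A$,
\[
\int_t^\infty q_r(o,z)\dd r\le F(t):=\int_t^\infty\frac{4\dd r}{\theta^{-1}(r)}.
\]
A change of variables gives $F(\theta(w))=8\int_w^\infty\vartheta(r)r^{-1}\dd r$. By Hardy's inequality, the $L^p$-norm of this function of $w$ is at most $8p$ times that of~$\vartheta$. H\"older's inequality then implies
\begin{equation}
\label{E:Hardy}
\int_0^\infty F(t)^{p-1}\dd t=2\int_0^\infty\vartheta(w)F(\theta(w))^{p-1}\dd w
\le2(8p)^{p-1}L^{2p-1}\int_0^\infty h(v)^p\dd v.
\end{equation}

Next, by \eqref{E:trace},
\[
g_s(o,z)^p=p\int_0^\infty q_t(o,z)\Bigl(\int_t^\infty q_r(o,z)\dd r\Bigr)^{p-1}\dd t
\le p\int_0^\infty q_t(o,z)F(t)^{p-1}\dd t.
\]
We insert this into \eqref{E:sweep} and use that $\sQ_s\le\sQ_1$ entrywise. The result is
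\begin{equation}
\label{E:mix}
\sum_{y\in V}g_s(o,y)^p\pi(y)\le p\int_0^\infty F(t)^{p-1}\alpha(t)\dd t,\qquad
\alpha(t):=\bigl(\ee^{-t(1-\sQ_1)}\tau\bigr)(o).
\end{equation}
We have $\int_0^t\alpha(r)\dd r=\sum_{j\ge0}\beta_j(\sQ_1^j\tau)(o)$, where $\beta_j$ is the probability that a Poisson variable with mean $t$ exceeds~$j$. The $\beta_j$ decrease and add up to~$t$, so summation by parts gives $\int_0^t\alpha(r)\dd r\le t\,\tau^*(o)$. Since $F^{p-1}$ is non-increasing, it is a mixture of indicators of intervals $(0,t)$. The right-hand side of \eqref{E:mix} is therefore at most $p\,\tau^*(o)\int_0^\infty F(t)^{p-1}\dd t$.

In view of \eqref{E:Hardy}, this proves \eqref{E:key} with $Z:=2p(8p)^{p-1}L^{2p-1}\tau^*(o)$, which depends on neither $s$ nor~$h$. The bound \eqref{E:weak} follows from Lemma~\ref{L:hiding}.
\end{proof}

\section{Counterexamples: construction}
\label{sec4}
\noindent
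Our graphs are arranged in levels whose densities decrease geometrically. As the walk climbs, it randomizes more and more coordinates of a binary string, and these must all be restored for it to return. Long paths attached to the levels serve as traps. A bounded change of conductances will allow the walk to reach a trap while randomizing far fewer coordinates.

Let $\Gamma$ be the group of finitely supported sequences $(\xi_1,\xi_2,\dots)$ with entries in $\Z/2\Z$, and let $\Gamma_j$ be the subgroup of sequences supported in $[1,j]$. The construction has three parameters:
\begin{itemize}
\item a non-decreasing integer-valued function $N$ on $\{0,1,\dots\}$ with $N(0)=0$, $N(j)\ge j$ and $b:=\sup_j[N(j+1)-N(j)]<\infty$;
\item a set $\JJ\subset\{1,2,\dots\}$;
\item an integer $\kappa\ge1$.
\end{itemize}
Let $U_j$ be the subgroup of sequences supported in $(N(j),N(j+1)]$. Let $\nu_j$ be the law of an element that is uniform on $U_j$ with probability $1/\kappa$ and is zero otherwise.

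Level $j\ge0$ contains the set of cosets $V_j:=\Gamma/\Gamma_j$, and consecutive levels are joined by
\begin{equation}
c(x,y):=\nu_j\bigl(\{\eta\colon x+\eta\subset y\}\bigr),\qquad x\in V_j,\ y\in V_{j+1}.
\end{equation}
For $j\in\JJ$ we attach to every vertex of $V_j$ a \emph{pipe}, that is, a path of
\begin{equation}
\ell_j:=\lceil2^j/j^2\rceil
\end{equation}
edges of unit conductance. Its vertices also have level~$j$. Multiplying all conductances by $\kappa2^b$, which does not affect the walk, produces a connected graph $G_\kappa$ of bounded degree. We write $\sP_\kappa$ for its transition kernel and $x_0$ for the zero element of~$V_0$. Adjacency in $G_\kappa$ does not depend on~$\kappa$.

The group $\Gamma$ acts by automorphisms on all $G_\kappa$ simultaneously. Its orbits are the vertices of a tree~$\T$, which consists of a \emph{spine} $\{0,1,\dots\}$ and one pipe at each $j\in\JJ$.

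\begin{lemma}
\label{L:unimod}
With a suitable random root, $G_1$ and $G_\kappa$ are unimodular and equivariantly roughly isometric.
\end{lemma}

\begin{proof}
Pick a vertex $x_w$ in each orbit $w\in\T$. If $w$ has level $j$, the stabilizer of $x_w$ has $n_w=2^j$ elements. Since $\sum_j2^{-j}(1+\ell_j)<\infty$, we may choose the root to be $x_w$ with probability proportional to $1/n_w$. For $\Phi\ge0$ invariant under $\Gamma$,
\[
\sum_w\frac1{n_w}\sum_y\Phi(x_w,y)=\sum_{w,w'}\frac1{n_wn_{w'}}\sum_{\gamma\in\Gamma}\Phi(x_w,\gamma x_{w'}).
\]
The right-hand side is unchanged when the two arguments of $\Phi$ are exchanged, because $\Phi(x_w,\gamma x_{w'})=\Phi(\gamma^{-1}x_w,x_{w'})$. So \eqref{E:MTP} holds for the two graphs jointly. We take the identity as the rough isometry and place the root in either copy of the vertex set with probability~$1/2$.
\end{proof}

Before rescaling, a vertex of $V_j$ has total conductance $1$ to $V_{j+1}$ and, if $j\ge1$, total conductance $2$ to~$V_{j-1}$. The walk from $x_0$ therefore projects to a Markov chain $W$ on~$\T$, started at~$0$, whose law $P$ does not depend on~$\kappa$. It is the walk on the network in which the spine edge $\{j,j+1\}$ and the edges of the pipe at $j$ have conductance~$2^{-j}$. The associated reversible measure $m$ satisfies
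\begin{equation}
\label{E:m}
m(0)=1\qquad\text{and}\qquad m(\T)\le10.
\end{equation}
Let $M_n$ be the highest level reached by time~$n$. Let $Y_n^i$ be the number of steps, up to time~$n$, across the spine edges $\{k,k+1\}$ with $k\ge i$. We use the convention $0^0:=1$.

\begin{lemma}
\label{L:formula}
For all $n\ge0$,
\begin{equation}
\label{E:exact}
\sP_1^{2n}(x_0,x_0)=E\bigl(2^{-N(M_{2n})};\,W_{2n}=0\bigr).
\end{equation}
For all $\kappa\ge1$ and $i\le j$, with $\sigma:=1-1/\kappa$,
\begin{equation}
\label{E:tilted}
\sP_\kappa^{2n}(x_0,x_0)\ge2^{-\max\{j,N(i)\}}\,E\bigl(\sigma^{Y^i_{2n}};\,W_{2n}=0,\,M_{2n}\le j\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The walk can be generated from $W$ by keeping track of a representative $\xi\in\Gamma$ of its current coset. At each crossing of $\{k,k+1\}$ we add to $\xi$ an independent sample from~$\nu_k$. At each downward crossing we also add an independent uniform bit to coordinate $k+1$. Call a crossing \emph{mixing} if the uniform component of $\nu_k$ is used; this happens with probability $1/\kappa$, independently of everything else.

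Condition on $W$ and on which crossings are mixing. At time $2n$, $\xi$ is then a sum of independent uniform elements of finite subgroups, and so is uniform on the subgroup $\Lambda$ that they generate. If $W_{2n}=0$, the conditional probability of being at $x_0$ is $1/|\Lambda|$. For $\kappa=1$ all crossings are mixing and $\Lambda=\Gamma_{N(M_{2n})}$, which gives \eqref{E:exact}. In general, given $W$, none of the crossings counted by $Y^i_{2n}$ is mixing with probability $\sigma^{Y^i_{2n}}$. In that case $\Lambda\subset\Gamma_{\max\{M_{2n},N(i)\}}$, which gives \eqref{E:tilted}.
\end{proof}

We need two estimates for $W$, whose proofs are given in Section~\ref{sec5}. In both, $c_1>0$ and $C_1<\infty$ are absolute constants. Set
\[
t_j:=2^j+\max\{4^i\colon i\in\JJ,\ i\le j\},\qquad\text{with }\max\emptyset:=0.
\]

\begin{lemma}
\label{L:upper}
For all $j\ge0$ and $n\ge1$,
\begin{equation}
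r_j(n):=P(W_{2n}=0,\,M_{2n}\le j)\le C_1\min\bigl\{4^jn^{-2},\ \ee^{-c_1n/t_j}\bigr\}.
\end{equation}
Moreover, $r_j(2^{j-2})\ge c_1$ for $j\ge2$.
\end{lemma}

\begin{lemma}
\label{L:lower}
Let $j\in\JJ$, $1\le i\le j$ and $\sigma\in[0,1]$. If $2n\le\ell_j^2$, then
\begin{equation}
\label{E:lower}
E\bigl(\sigma^{Y^i_{2n}};\,W_{2n}=0,\,M_{2n}\le j\bigr)\ge c_1\,4^{i-2j}\sigma^{36(j-i)}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:sharp} from Lemmas~\ref{L:upper}--\ref{L:lower}]
We take $G':=G_1$ and $G:=G_\kappa$, with $\kappa$ so large that $(1-1/\kappa)^{36}\ge2^{-\epsilon}$. By \eqref{E:exact},
\begin{equation}
\label{E:sum}
\sup_{j\ge0}2^{-N(j)}r_j(n)\le\sP_1^{2n}(x_0,x_0)\le\sum_{j\ge0}2^{-N(j)}r_j(n).
\end{equation}
By \eqref{E:tilted} and \eqref{E:lower}, whenever $j\in\JJ$, $i\ge1$, $N(i)\le j$ and $2n\le\ell_j^2$,
\begin{equation}
\label{E:gain}
\sP_\kappa^{2n}(x_0,x_0)\ge c_1\,2^{2i-(5+\epsilon)j}.
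\end{equation}

(1) Let $\beta:=d-2>2$, $N(j):=\lfloor\beta j\rfloor$ and $\JJ:=\{1,2,\dots\}$. Then $t_j\le2\cdot4^j$. Fix $\delta\in(0,1)$. By Lemma~\ref{L:upper}, the terms of the sum in \eqref{E:sum} with $4^j\le n^{1-\delta}$ contribute less than any power of~$1/n$. The other terms contribute at most
\[
2C_1n^{-2}\sum_{j\colon4^j>n^{1-\delta}}2^{-(\beta-2)j}=O\bigl(n^{-2-(1-\delta)(\beta-2)/2}\bigr).
\]
Hence $\dlow(G_1)\ge\beta+2=d$.

For the lower bounds, let $j$ be the least integer with $\ell_j^2\ge2n$, so that $4^j=n^{1+o(1)}$. Lemma~\ref{L:lower} with $i=j$ and $\sigma=1$ gives $r_j(n)\ge c_14^{-j}$. So $\sP_1^{2n}(x_0,x_0)\ge c_12^{-dj}$ by \eqref{E:sum}, and $d_s(G_1)=d$. On the other hand, \eqref{E:gain} with $i:=\lfloor j/\beta\rfloor$ applies for all large $n$ and shows that $\dup(G_\kappa)\le5-2/\beta+\epsilon$.

\smallskip
(2) Let $a:=d/2>2$. Define $i_1:=1$, $j_k:=\lceil ai_k\rceil$ and $i_{k+1}:=2j_k$. Put $\JJ:=\{j_k\colon k\ge1\}$ and
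\[
N(j):=\Bigl\lceil\max\Bigl\{aj,\ \sup_{k\ge1}\min\bigl\{4a(j-i_k),\,2aj_k\bigr\}\Bigr\}\Bigr\rceil.
\]
This function is non-decreasing, vanishes at zero and has increments at most $4a+1$. Using $j_k\ge2i_k$ and $i_{k+1}=2j_k$, we find
\[
N(j)\ge aj,\qquad N(j_k)\ge2aj_k,\qquad N(i_k)=j_k.
\]
The first two properties imply $t_j\le2\cdot2^{N(j)/a}$ for all~$j$. For $a'\in(0,a)$, Lemma~\ref{L:upper} bounds $r_j(n)$ by a constant times $(t_j/n)^{a'}$. So, by \eqref{E:sum},
\[
\sP_1^{2n}(x_0,x_0)\le Cn^{-a'}\sum_{j\ge0}2^{-(1-a'/a)N(j)}=O(n^{-a'}).
\]
Conversely, for $n=2^{i_k-2}$ with $k\ge2$, \eqref{E:sum} and the last claim of Lemma~\ref{L:upper} bound this probability from below by $c_12^{-j_k}$, which is of order~$n^{-a}$. Hence $\dlow(G_1)=d$.

Finally, apply \eqref{E:gain} with $i:=i_k$, $j:=j_k$ and $n:=\lfloor\ell_j^2/2\rfloor$. As $k\to\infty$ we have $i/j\to1/a$ and $4^j=n^{1+o(1)}$. So $\dlow(G_\kappa)\le5-2/a+\epsilon=5-4/d+\epsilon$.
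\end{proof}

\section{Counterexamples: trapping estimates}
\label{sec5}
\noindent
Both lower bounds still to be proved use the same inequality. If $\sR$ is a substochastic kernel on a subset of $\T$ containing $0$ and is reversible with respect to~$m$, then Cauchy-Schwarz and \eqref{E:m} give
\begin{equation}
\label{E:CS}
\sR^{2n}(0,0)=\sum_w\frac{\sR^n(0,w)^2}{m(w)}\ge\frac1{10}\Bigl(\sum_w\sR^n(0,w)\Bigr)^2.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L:upper}]
Let $\sR$ be the kernel of $W$ killed on reaching level $j+1$, so that $r_j(n)=\sR^{2n}(0,0)$. Let $g(v,w):=\sum_k\sR^k(v,w)/m(w)$. For a spine vertex $v\le j$, the number $g(v,v)$ is the effective resistance between $v$ and $j+1$. Hence $g(v,w)\le g(v,v)\le2^{j+1}$ for all~$w$. Since $\sR^{2k}(0,0)$ is non-increasing in~$k$,
\[
n^2r_j(n)\le\sum_{k\ge0}(k+1)\sR^k(0,0)=\sum_wg(0,w)^2m(w)\le40\cdot4^j.
\]

The expected lifetime from a spine vertex $v$ is $\sum_wg(v,w)m(w)\le20\cdot2^j$. From a pipe at level~$i$, the spine is reached in expected time at most $\ell_i^2\le4^i$. So the expected lifetime is at most $20t_j$ from every starting point. By Markov's inequality, the chain survives each further $40t_j$ steps with probability at most~$1/2$. This proves the exponential bound.

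For the last claim, reversibility gives $P(W_k=j+1)\le m(j+1)\le2^{1-j}$ for all~$k$. Thus $P(M_n\le j)\ge1/2$ for $n=2^{j-2}$, and \eqref{E:CS} yields $r_j(n)\ge1/40$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:lower}]
Let $\sR$ be the kernel of $W$ killed at level $j+1$, with the entries for the spine edges $\{k,k+1\}$, $k\ge i$, multiplied by $\sigma$ in both directions. This kernel is reversible with respect to~$m$, and the left-hand side of \eqref{E:lower} equals $\sR^{2n}(0,0)$. By \eqref{E:CS} it suffices to show that
\begin{equation}
\label{E:survive}
E\bigl(\sigma^{Y^i_n};\,M_n\le j\bigr)\ge\frac1{48}\,2^{i-2j}\sigma^{18(j-i)}.
\end{equation}
The chain is recurrent, so it reaches the spine vertex~$i$. Consider the event that, from its first visit there,
\begin{enumerate}
\item[(a)] its moves along the spine take it to $j$ in at most $18(j-i)$ moves, all of which end above~$i$;
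\item[(b)] it then steps into the pipe at $j$ and reaches the far end before returning to~$j$;
\item[(c)] it then avoids $j$ for $n$ further steps.
\end{enumerate}
However long (a) and (b) take, on this event we have $M_n\le j$ and $Y_n^i\le18(j-i)$.

Condition (a) is void if $i=j$, so let $i<j$. From any level $k\ge1$, the next spine move is upward with probability~$1/3$. The probability of a sequence of moves from $i$ to $j$ is therefore $2^{i-j}$ times its probability for the walk on $\Z$ that moves up with probability~$2/3$. The latter walk stays above its starting point forever with probability~$1/3$. Its mean hitting time of $j$ is $3(j-i)$, so that time exceeds $18(j-i)$ with probability at most~$1/6$. Hence (a) has probability at least $2^{i-j}/6$.

Given (a), condition (b) has probability $1/(4\ell_j)\ge2^{-j}/4$ by gambler's ruin. Afterwards, until $j$ is hit, the distance from the far end of the pipe evolves as the absolute value of a simple random walk on~$\Z$. By Kolmogorov's inequality, (c) fails with probability at most $n/\ell_j^2\le1/2$. Multiplying the three bounds gives \eqref{E:survive}.
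\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:five}]
An ergodic, invariantly non-amenable unimodular graph $G$ of finite mean degree admits a non-empty invariant percolation $G'$ with positive Cheeger constant. This is Theorem~3.2 of Angel, Hutchcroft, Nachmias and Ray~\cite{AHNR}, which goes back to Benjamini, Lyons and Schramm~\cite{BLS} and to~\cite{AL}. The inclusion is $1$-regular, so $G'\preceq G$. By Cheeger's inequality, return probabilities on $G'$ decay exponentially. Theorem~\ref{T:compare}(3) thus applies with every $d>4$ and gives $\dlow(G)\ge5$.

For the example, take $N(j):=j$, $\JJ:=\{1,2,\dots\}$ and $\kappa:=1$ in Section~\ref{sec4}. Before rescaling, the network is then a tree with unit conductances. Join each vertex of level $0$ by a new edge to a vertex of level $0$ in a fresh copy of this tree, and iterate so that every vertex of level $0$ lies on exactly one new edge. The free product $\Gamma*(\Z/2\Z)$ acts on the resulting tree, with orbits again indexed by $\T$ and stabilizers of the same sizes. The proof of Lemma~\ref{L:unimod} therefore makes the tree unimodular. It is ergodic because only the root is random, and it is invariantly non-amenable because it has infinitely many ends \cite[Section~8]{AL}.

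Kill the walk from $x_0$ when it first uses a new edge. Its projection is $W$ killed with probability $1/2$ at each visit to~$0$, and is reversible once $m(0)$ is changed to~$2$. For $i=1$, the paths in (a)--(c) visit $0$ only at time zero. So \eqref{E:lower} with $i=\sigma=1$ remains valid for the killed chain, with a smaller constant. As in \eqref{E:exact}, we obtain
\[
\sP^{2n}(x_0,x_0)\ge c\,2^{-j}\,4^{-2j}\qquad\text{whenever }2n\le\ell_j^2,
\]
for some $c>0$. The least such $j$ satisfies $4^j=n^{1+o(1)}$. Hence $\dup\le5$, and so $d_s=5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~Aldous and R.~Lyons, Processes on unimodular random networks, \textit{Electron. J. Probab.} \textbf{12} (2007), 1454--1508.

\bibitem{AHNR} O.~Angel, T.~Hutchcroft, A.~Nachmias and G.~Ray, Unimodular hyperbolic triangulations: circle packing and random walk, \textit{Invent. Math.} \textbf{206} (2016), 229--268.

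\bibitem{Barlow} M.T.~Barlow, Random walks on supercritical percolation clusters, \textit{Ann. Probab.} \textbf{32} (2004), 3024--3084.

\bibitem{BLS} I.~Benjamini, R.~Lyons and O.~Schramm, Percolation perturbations in potential theory and random walks, in \textit{Random Walks and Discrete Potential Theory}, Cambridge Univ. Press, 1999, 56--84.

\bibitem{BBHK} N.~Berger, M.~Biskup, C.E.~Hoffman and G.~Kozma, Anomalous heat-kernel decay for random walk among bounded random conductances, \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{44} (2008), 374--392.

\bibitem{BB} M.~Biskup and O.~Boukhadra, Subdiffusive heat-kernel decay in four-dimensional i.i.d.\ random conductance models, \textit{J. London Math. Soc.} \textbf{86} (2012), 455--481.

\bibitem{BC} R.~Burioni and D.~Cassi, The spectral dimension and geometrical universality on graphs, \textit{J. Phys. IV France} \textbf{8} (1998), Pr6, 81--85.

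\bibitem{CKS} E.A.~Carlen, S.~Kusuoka and D.W.~Stroock, Upper bounds for symmetric Markov transition functions, \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{23} (1987), 245--287.

\bibitem{DP} J.~Ding and Y.~Peres, Sensitivity of mixing times, \textit{Electron. Commun. Probab.} \textbf{18} (2013), no.~88.

\bibitem{FM} L.R.G.~Fontes and P.~Mathieu, On symmetric random walks with random conductances on $\Z^d$, \textit{Probab. Theory Related Fields} \textbf{134} (2006), 565--602.

\bibitem{G} A.~Grigor'yan, Heat kernel upper bounds on a complete non-compact manifold, \textit{Rev. Mat. Iberoamericana} \textbf{10} (1994), 395--452.

\bibitem{HHW} K.~Hattori, T.~Hattori and H.~Watanabe, Gaussian field theories on general networks and the spectral dimensions, \textit{Progr. Theoret. Phys. Suppl.} \textbf{92} (1987), 108--143.

\bibitem{H} J.~Hermon, On sensitivity of uniform mixing times, \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{54} (2018), 234--248.

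\bibitem{K} U.~Krengel, \textit{Ergodic Theorems}, de Gruyter, Berlin, 1985.

\bibitem{Lee1} J.R.~Lee, Conformal growth rates and spectral geometry on distributional limits of graphs, \textit{Ann. Probab.} \textbf{49} (2021), 2671--2731.

\bibitem{Lee2} J.R.~Lee, Relations between scaling exponents in unimodular random graphs, \textit{Geom. Funct. Anal.} \textbf{33} (2023); arXiv:2007.06548.

\bibitem{L} R.~Lyons, Monotonicity of average return probabilities for random walks in random environments, \textit{Contemp. Math.} \textbf{719} (2018), 1--9.

\bibitem{TL} T.~Lyons, Instability of the Liouville property for quasi-isometric Riemannian manifolds and reversible Markov chains, \textit{J. Differential Geom.} \textbf{26} (1987), 33--66.

\bibitem{PSC} Ch.~Pittet and L.~Saloff-Coste, On the stability of the behavior of random walks on groups, \textit{J. Geom. Anal.} \textbf{10} (2000), 713--737.

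\bibitem{V} N.Th.~Varopoulos, Isoperimetric inequalities and Markov chains, \textit{J. Funct. Anal.} \textbf{63} (1985), 215--239.

\end{thebibliography}

\end{document}
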